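\documentclass[oneside,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Lattice points in quadratic shells]{The Optimal Power Saving for Lattice Points in Quadratic Shells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q$ be a non-degenerate quadratic form in $d\ge5$ variables, of any signature. We count the lattice points of the shell $a\le Q[x-M]\le b$ in a cube of size $r$. If $Q$ has diophantine type $\kappa$ and $b-a$ is bounded, their number differs from the volume by $O(r^{d-2-\nu+\eps})$, where $\nu=\min\{\frac12,\frac{d-2}{(d-1)(1+\kappa)}\}$, uniformly in the position of $[a,b]$. This exponent is best possible for every $d\ge5$, every signature and every $\kappa\ge1$. For each individual form we determine the exact exponent of the uniform remainder, whenever it exceeds $d-5/2$, in terms of approximations of $Q$ by rational matrices.
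\end{abstract}

\maketitle

\section{Introduction}

Let $Q$ be a non-degenerate real quadratic form in $d$ variables, and let $\Delta$ be the relative error made when the number of lattice points of $\{a\le Q[x-M]\le b\}$ in the cube $[-r,r]^d$ is replaced by the volume. For irrational indefinite forms with $d\ge5$, the quantitative Oppenheim theorem of Eskin, Margulis and Mozes \cite{EMM} (see \cite{MM} for $M\ne0$) says that $\Delta\to0$ as $r\to\infty$. This paper concerns the true speed of convergence.

Effective bounds were obtained by Bentkus and G\"otze \cite{BG} for $d\ge9$, and by G\"otze \cite{G} for ellipsoids with $d\ge5$. Elsner \cite[Theorems 2.1, 2.2, 2.5]{E} treated $d\ge5$ for differences of two definite forms in separate variables. Buterus, G\"otze, Hille and Margulis \cite{BGHM} removed this restriction. In the last three papers the remainder is bounded by an integral of a theta sum. The normalized sum is at most $\Gamma^{-1/2}$ in size, where $\Gamma$ is a normalized product of Minkowski minima, but only $\Gamma^{-1/2+2/d}$ survives the integration. For indefinite forms of diophantine type $\kappa$ the resulting exponent in \cite{BGHM}, stated there for the gaps between values, is
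\[
\nu_0=\frac{2d-8}{2d+3\kappa d-4\kappa}.
\]
Exact exponents go back to Jarn\'{\i}k \cite{J} and Divi\v s \cite{Di}, who considered diagonal ellipsoids with many repeated coefficients.

We show that the loss of $2/d$ can be avoided for all forms, down to the level $r^{d-5/2}$. For $d=5$ this level is $r^{d/2}$, which corresponds to square root cancellation in the theta sum. It follows that $\Delta\ll r^{-\nu+\eps}$ with
\begin{equation}\label{nu}
\nu=\min\Bigl\{\frac12,\ \frac{d-2}{(d-1)(1+\kappa)}\Bigr\}.
\end{equation}
For $d=5$ and $\kappa=1$ we have $\nu=3/8$ and $\nu_0=2/21$. In general $\nu>\nu_0$ whenever $\nu_0<1/2$, hence for all $\kappa$ if $d\le8$ and for all $d$ if $\kappa\ge2/3$. We also prove matching lower bounds. These concern estimates that are uniform in $[a,b]$, as our upper bounds are. We obtain no saving beyond $r^{-1/2}$, and we do not prove that $\nu$ is optimal for $\kappa<1$. Because of the factor $r^\eps$, our bounds do not contain the known ones for rational forms and forms of Liouville type.

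The reduction to the geometry of numbers follows \cite{Da,G,E}, and the recursion over scales in Lemma \ref{recursion} is a variant of those in \cite{EMM,BGHM}. The new ingredient is Theorem \ref{count}, which counts rational symmetric matrices near the line $\R Q$. The gap principle of \cite{G} compares two approximations. We compare four, and find that a dense cluster of approximations lies, up to perturbations of rank one, on a single rational curve. An argument in the spirit of the linearization of Dani and Margulis \cite{DM} then shows that either clusters are rare or they all lead to one pencil of matrices.

Section 2 contains the statements and Section 3 their proofs. The auxiliary results are proved in Section 4.

\section{Results}

Throughout, $d\ge5$ and $Q[x]=\langle Qx,x\rangle$ with a real invertible symmetric matrix $Q$. Implied constants may depend on $Q$ and on small exponents such as $\eps$. We write $\|\cdot\|$ for the operator norm and $e(x)=e^{2\pi ix}$. Put $C_r=[-r,r]^d$ and
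\[
\mathcal E_r=\{x\in C_r: a\le Q[x-M]\le b\},\qquad
\cR(r;a,b,M)=\bigl|\#(\mathcal E_r\cap\Z^d)-\vol\mathcal E_r\bigr|,
\]
so that $\Delta=\cR/\vol\mathcal E_r$.

The letter $P$ always denotes a rational symmetric $d\times d$ matrix. Its \emph{height} $h(P)$ is the index in $\Z^d$ of the lattice $\Lambda_P=\{n\in\Z^d:Pn\in\Z^d\}$. For invertible $P$ let
\[
W(P)=\|P\|\,h(P)^{1/2},\qquad \delta(P)=\min_{t\in\R}\|P-tQ\|,\qquad \vartheta(P)=\delta(P)/\|P\|.
\]
The matrix $h(P)P$ is integral, and $h(P)\|P\|^d\ge h(P)|\det P|\ge1$. In particular $W(P)\ge1$. Suprema and infima over $P$ are taken over invertible matrices. For $\beta\ge1$ define
\[
\rho(r,\beta)=\sup_P\,W(P)^{-1}\bigl(1+r^2\vartheta(P)\max\{\|P\|,\beta^{-1}\}\bigr)^{-1/4}.
\]
Then $r^{-1/2}\ll\rho(r,\beta)\le1$.

\begin{theorem}\label{main}
Let $\eps>0$. For all $r\ge2$, $a\le b$ and $M\in C_r$ we have, with $\beta=1+b-a$,
\[
\cR(r;a,b,M)\ll r^{d-2+\eps}\bigl(\rho(r,\beta)+\beta/r\bigr).
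\]
The term $\beta/r$ may be omitted if the whole shell $\{a\le Q[x-M]\le b\}$ lies in $C_{r/2}$.
\end{theorem}

The term $\beta/r$ comes from the faces of the cube. We say that $Q$ has \emph{type} $\kappa>0$ if $\|B-tQ\|\gg\|B\|^{-\kappa}$ for all integral matrices $B\ne0$ and all real $t$. Up to the value of the constant, this is the definition in \cite{BGHM}.

\begin{theorem}\label{type}
Let $\nu$ be given by \eqref{nu}.
\begin{enumerate}
\item If $Q$ has type $\kappa$, then $\cR(r;a,b,M)\ll(1+b-a)\,r^{d-2-\nu+\eps}$ in the range of Theorem \ref{main}. If $Q$ is also indefinite and $a<b$ and $M$ are fixed, then $\Delta=O(r^{-\nu+\eps})$.
\item For every signature and every $\kappa\ge1$ there is a form of that signature and of type $\kappa$ such that, for every $\eps>0$,
\[
\limsup_{r\to\infty}\ r^{-(d-2-\nu-\eps)}\sup_{0\le b-a\le1}\cR(r;a,b,0)=\infty .
\]
\end{enumerate}
\end{theorem}

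Let $\sigma(Q)$ be the supremum of the numbers $\sigma\in(0,\frac12]$ with $\inf_PW(P)^2\delta(P)^\sigma>0$, and put $\sigma(Q)=0$ if there are none. This invariant governs the remainder of an individual form.

\begin{theorem}\label{exact}
Let $0\le\sigma\le\frac12$. The estimate
\begin{equation}\label{exacteq}
\cR(r;a,b,M)\ll r^\eps\bigl(r^{d-2-\sigma}+(b-a)\,r^{d-3}\bigr)
\end{equation}
holds for every $\eps>0$, uniformly in $r\ge2$, $a\le b$ and $M\in C_r$, if and only if $\sigma\le\sigma(Q)$.
\end{theorem}

\begin{corollary}\label{cor}
\begin{enumerate}
\item Let $Q$ be indefinite of type $\kappa$, and fix $M$. There is $c>0$ such that, for large $r$, every interval of length $r^{-\nu+\eps}$ in $[-cr^2,cr^2]$ contains a value $Q[x-M]$ with $x\in\Z^d\cap C_r$.
\item If $Q$ is positive definite, the number of lattice points in the ellipsoid $Q[x-M]\le r^2$ differs from its volume by $O(r^{d-2-\sigma(Q)+\eps})$, uniformly in $M$.
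\end{enumerate}
\end{corollary}

\section{Proofs}

We begin with the consequences of Theorem \ref{main}.

\begin{proof}[Proof of Theorem \ref{type} (1), of sufficiency in Theorem \ref{exact}, and of Corollary \ref{cor}]
Let $Q$ have type $\kappa$ and put $B=h(P)P$. Then $\vartheta(P)\gg\|B\|^{-1-\kappa}$, so
\[
W(P)=\|B\|^{\frac{d-2}{2d-2}}\bigl(h(P)\|P\|^d\bigr)^{\frac1{2d-2}}\ge\|B\|^{\frac{d-2}{2d-2}}\gg\vartheta(P)^{-\nu/2}.
\]
Since $(1+x)^{-1/4}\le x^{-\nu/2}$, we get $\rho(r,\beta)\le\beta^{1/4}\rho(r,1)\ll\beta^{1/4}r^{-\nu}$. In the same way $\rho(r,\beta)\ll r^{-\sigma(Q)+\eps}$ for every $Q$, uniformly in $\beta$. For indefinite $Q$, fixed $M$ and large $r$, we have $\vol\mathcal E_r\gg(b-a)r^{d-2}$ whenever $|a|,|b|\le cr^2$, with some $c>0$ \cite[Lemma 8.2]{BG}. All the assertions now follow from Theorem \ref{main}. For the ellipsoid, reduce $M$ modulo $\Z^d$ and replace $r$ by a large multiple of $r$.
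\end{proof}

Write $|\Gamma|$ for the covolume of a discrete group $\Gamma$ in its span, with $|\{0\}|=1$. For $y>0$ let
\[
\Lambda(t,y)=\{(y^{1/2}n,\,y^{-1/2}(m-tQn)):n,m\in\Z^d\},\qquad
\alpha(t,y)=\max_{\Gamma\subset\Lambda(t,y)}|\Gamma|^{-1},
\]
where $\Gamma$ runs over subgroups of all ranks. The function $\alpha$ is even in $t$, and $\alpha(t,y)\asymp\alpha(t',y')$ if $|t-t'|\ll y\asymp y'$. Put
\[
\rho_T(r)=r^{-1/2}+\sup_P\frac{\min\{1,T/\|P\|\}^{d/2-2}}{W(P)\,(1+r^2T\vartheta(P))^{1/4}} .
\]
Theorem \ref{main} rests on the following mean value estimate.

\begin{theorem}\label{mean}
If $r\ge2$ and $T\in2^{\Z}$ satisfies $r^{-1}\ll T\ll r$, then
\[
\frac1T\int_T^{2T}\alpha(t,r^{-2})^{1/2}\,dt\ll r^{d/2-2+\eps}\rho_T(r).
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\eps$ is small and $r$ is large. Convolve the indicator function of $[-r\mp r^\eps,r\pm r^\eps]$ with a fixed smooth probability density, dilated so that its support is $[-r^\eps,r^\eps]$. Let $w_\pm$ be the $d$-fold tensor power of the result, so that $0\le w_-\le1_{C_r}\le w_+$. Let $g_-\le1_{[a,b]}\le g_+$ be the Beurling--Selberg functions \cite{V}, for which $\|g_\pm-1_{[a,b]}\|_1=1/r$ and $\hat g_\pm$ is supported in $[-r,r]$. Then $\hat g_\pm(t)\ll\min\{\beta,1/|t|\}$.

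The number of lattice points in $\mathcal E_r$ lies between the two sums $\sum_xw_\pm(x)g_\pm(Q[x-M])$. By Lemma \ref{volume}, the corresponding integrals equal $\vol\mathcal E_r+O(r^{d-3}+(b-a)r^{d-3+\eps})$. The last term is absent if the shell lies in $C_{r/2}$. By Fourier inversion it remains to bound
\[
\int_{|t|\le2r}\min\{\beta,|t|^{-1}\}\,|\theta(t)-\theta_0(t)|\,dt,\qquad
\theta(t)=\sum_{x\in\Z^d}w_\pm(x)\,e(\tfrac t2Q[x-M]),
\]
where $\theta_0$ is the integral corresponding to $\theta$.

If $|t|\le c/r$ with $c$ small, the gradient of the phase has length at most $1/2$ on the support of $w_\pm$. Poisson summation and repeated integration by parts give $\theta-\theta_0\ll r^{-10}$. In the last assertion of the theorem we may assume $\beta\ll r^2$, so this range is negligible in all cases. By Lemma \ref{weyl} and Theorem \ref{mean}, the range $|t|>c/r$ contributes
\[
\ll r^{d/2+\eps}+r^{d-2+2\eps}\max_T\,\min\{1,\beta T\}\rho_T(r).
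\]
We have $\max\{\|P\|,1/\beta\}\le T\max\{1,\|P\|/T\}\max\{1,1/(\beta T)\}$. Hence the maximum over $T$ is $\ll\rho(r,\beta)$. Finally $r^{d/2}\ll r^{d-2}\rho(r,\beta)$, since $d\ge5$.
\end{proof}

To prove Theorem \ref{mean}, fix a small $\eta>0$, let $X$ be large in terms of $\eta$ and $Q$, and let $T\in[1,X]$ be an integer. We write $U\lesssim V$ for $U\ll X^{C\eta}V$ with $C$ depending only on $d$, and $U\approx V$ if $U\lesssim V\lesssim U$. Put
\[
G(r)=r^{(5-d)/2}\,\frac1T\int_T^{2T}\alpha(t,r^{-2})^{1/2}\,dt,\qquad G^*(r)=\sup_{1\le r'\le r}G(r'),
\]
with $G^*(r)=0$ for $r<1$. A set $\cT\subset[T,2T)$ is \emph{$r$-admissible} if its points are at least $4\|Q^{-1}\|r^{-2}$ apart and each $t\in\cT$ comes with a rational symmetric matrix $P_t$ such that $\|P_t-tQ\|\le r^{-2}$. The differences $P_t-P_{t'}$ with $t\ne t'$ are then invertible.

\begin{theorem}\label{count}
Let $1\le r\le X$ and $1\le H\le r^d$. If $\cT$ is $r$-admissible and $H/2<h(P_t)\le H$ for all $t\in\cT$, then
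\[
\#\cT\lesssim TH^{1/2}\bigl(\rho_T(r)+r^{-1/2}G^*(C_QH^{1/d})\bigr),
\]
where $C_Q$ depends only on $Q$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{mean}]
First let $1\le r,T\le X$. In Lemma \ref{recursion}, the points with $h(P_t)>r'^dX^{-\eps}$ contribute $\ll r'^{(5-d)/2}X^{\eps/2}\le X^{\eps/2}$ to $\Sigma(r')$, because $\#\cT\ll Tr'^2$. Split the other points dyadically by height and apply Theorem \ref{count}. The function $r^{1/2}\rho_T(r)$ is non-decreasing and at least $1$, so
\[
G^*(r)\lesssim X^{\eps/2}r^{1/2}\rho_T(r)+G^*(C_QrX^{-\eps/d}).
\]
After $O(d/\eps)$ iterations the last term vanishes. If $\eta$ is small in terms of $\eps$ and $d$, we obtain
\begin{equation}\label{Gbound}
G(r)\ll X^\eps r^{1/2}\rho_T(r)\qquad(1\le r,T\le X).
\end{equation}
With $X\asymp r$ this settles the case $T\ge1$.

Now let $T\le\frac12$, and mark with a prime the objects attached to $Q^{-1}$. The map $(x_1,x_2)\mapsto(Qx_1+yt^{-1}x_2,-Q^{-1}x_2)$ takes $\Lambda(t,y)$ to $\Lambda'(1/t,y/t^2)$. Hence $\alpha(t,y)\asymp\alpha'(1/t,y/t^2)$ for $y\ll t$. Apply \eqref{Gbound} to $Q^{-1}$ with $T'=1/(2T)$, $r'=\max\{1,rT\}$ and $X\asymp r$. It remains to check that
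\[
T^{d/2-2}\rho'_{T'}(r')\ll\rho_T(r).
\]
The term $r'^{-1/2}$ is acceptable, as $d\ge5$. So are the matrices $P'$ with $\vartheta'(P')\ge c$, since they contribute $\ll r'^{-1/2}$ to $\rho'_{T'}(r')$. If $\vartheta'(P')<c$ and $c$ is small, then $P=P'^{-1}$ satisfies
\[
\|P\|\asymp\|P'\|^{-1},\qquad\vartheta(P)\ll\vartheta'(P'),\qquad h(P')=h(P)|\det P|\asymp h(P)\|P\|^d .
\]
Therefore $T^{d/2-2}$ times the term of $P'$ is $\ll$ the term of $P$ in $\rho_T(r)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
The claim is trivial for bounded $r$. So let $r$ be large; then every $P_t$ is invertible. If $H\le r$, Lemma \ref{pencil} applies. Assume $H>r$. Any quantity $\lesssim T(H/r)^{1/2}$ is acceptable, and in particular $T$ is.

Let $Y=\lceil X^\eta\rceil$. Divide $[T,2T)$ into unit intervals, divide each of these into $Y$ equal half-open children, and so on. After $O(1/\eta)$ generations no interval contains two points of $\cT$. Call an interval \emph{rich} if at least $X^{\eta^2}$ of its children meet $\cT$. Assign each point of $\cT$ to the smallest rich interval containing it, or to its unit interval if there is none. An interval receives at most $Y\cdot X^{O(\eta)}\lesssim1$ points. It therefore suffices to count the rich intervals $I=[t_0,t_0+\ell)$ of one length $\ell\le1$. Put
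\begin{equation}\label{RK}
R=r\ell^{1/2},\qquad K=H\ell^{d/2},\qquad\text{so that}\qquad \ell^{-1}(K/R)^{1/2}=(H/r)^{1/2}\ell^{(d-5)/4}.
\end{equation}
For two points of $\cT\cap I$ we have $1\le H^2|\det(P_t-P_{t'})|\ll K^2$. Thus $K\gg1$, that is, $\ell^{-1/2}\le C_QH^{1/d}$.

Let $C_1$ be large in terms of $d$, and let $C_2$ be much larger. If $R/K<X^{C_2\eta}$, then by \eqref{RK} the total number $T/\ell$ of intervals is acceptable. Moreover, the number of intervals with $\alpha(t_0,\ell)>R/K$ is
\[
\ll\ell^{-1}(K/R)^{1/2}\int_T^{2T}\alpha(t,\ell)^{1/2}\,dt=T(H/r)^{1/2}G(\ell^{-1/2}),
\]
which is also acceptable. We are left with the rich intervals for which
\begin{equation}\label{critical}
R/K\ge X^{C_2\eta},\qquad A:=\alpha(t_0,\ell)\le R/K.
\end{equation}
Call them \emph{critical}, and put $S=X^{-C_1\eta}R/K$.

Lemma \ref{structure} attaches to each critical $I$ a point $t_I\in\cT\cap I$ and an operator valued polynomial $\psi_I$ of degree at most two, with $\|\psi_I\|\lesssim r^{-2}$ on $I$. Let $\cT'$ be the set of the points $t_I$. Let $J_I$ be the largest closed interval centred at $t_I$, of radius at most $2T$, on which $\|\psi_I\|\le Sr^{-2}$. Since $\|\psi_I(t)\|\lesssim r^{-2}(1+|t-t_I|/\ell)^2$, we have $J_I\supset I$. Moreover, either $J_I$ has radius $2T$ or $|J_I|\gtrsim S^{1/2}\ell$.

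If some $J_I$ has radius $2T$, then Lemma \ref{rigid} (2) shows that Lemma \ref{pencil} applies to $\cT'$, and we are done.

Otherwise $\|\psi_I\|$ attains the value $Sr^{-2}$ on $J_I$ for every $I$, and so does a matrix coefficient of $\psi_I$ with respect to unit vectors. This coefficient is a real quadratic polynomial, and by Lemma \ref{rigid} (1) it is $O(r^{-2})$ on $\cT'\cap J_I$. Hence $\cT'\cap J_I$ lies in two intervals of length $\ll S^{-1/2}|J_I|$. Each interval of the grid contains at most one point of $\cT'$, so
\[
\#(\cT'\cap J_I)\ll1+S^{-1/2}|J_I|/\ell\lesssim S^{-1/2}|J_I|/\ell .
\]
Cover $\cT'$ by some of the $J_I$, with multiplicity at most two. By \eqref{RK} this gives $\#\cT'\lesssim S^{-1/2}T/\ell\lesssim T(H/r)^{1/2}$.
\end{proof}

We turn to the lower bounds. For $0<L\le r^2$ let $\cR_L(r)$ be the supremum of $\cR(r;a,b,0)$ over $0\le b-a\le L$. For $\Phi\in C^1(\R)$, integration by parts on intervals of length $L$ gives
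\begin{equation}\label{test}
\sum_{x\in\Z^d\cap C_r}\Phi(Q[x])-\int_{C_r}\Phi(Q[x])\,dx\ll\cR_L(r)\int_{|s|\ll r^2}\bigl(L^{-1}|\Phi(s)|+|\Phi'(s)|\bigr)\,ds .
\end{equation}
Let $\mathcal G(P)$ denote the mean of $e(P[x])$ over $x\in\Z^d/\Lambda_P$.

\begin{proof}[Proof of necessity in Theorem \ref{exact}]
Suppose that $\sigma(Q)<\sigma_1<\sigma_2<\sigma$. There is a sequence of matrices $P$ with $W(P)^2\delta(P)^{\sigma_1}\to0$. Take $r=\lceil\delta(P)^{-\sigma_1/(2\sigma_2)}\rceil$, or any sufficiently large integer if $\delta(P)=0$. Then $r\to\infty$, and with $W=W(P)$ and $h=h(P)$ we have
\[
W\ll r^{\sigma_2},\qquad\delta(P)\ll r^{-2\sigma_2/\sigma_1}.
\]
By Lemma \ref{gauss} (1) we may assume, after multiplying $P$ by a bounded power of $2$, that $|\mathcal G(P)|\ge h^{-1/2}$.

From $h\|P\|^d\ge1$ we get $\|P\|\gg r^{-1/3}$, and then $h\ll r^{5/3}$. Non-zero vectors of $\Lambda_P$ have length at least $\max\{1,\|P\|^{-1}\}$. So the last successive minimum of $\Lambda_P$ is $\ll h\min\{1,\|P\|\}^{d-1}\le W^2\ll r^{2\sigma_2}$. Choose $t$ with $\|P-tQ\|=\delta(P)$; then $|t|\asymp\|P\|$. We use \eqref{test} with $\Phi(s)=e(ts)$ and $L=1/|t|$. By Lemma \ref{gauss} (2) the sum has modulus $\gg r^dh^{-1/2}$, and by Lemma \ref{weyl} the integral is of smaller order. Hence $\cR_L(r)\gg r^{d-2}/W$. But $r^{d-2-\sigma}\ll r^{\sigma_2-\sigma}r^{d-2}/W$ and $Lr^{d-3}\ll r^{-1/6}r^{d-2}/W$. So \eqref{exacteq} fails for small $\eps$.
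\end{proof}

\begin{proof}[Proof of Theorem \ref{type} (2)]
Let $D$ be a diagonal matrix with entries $\pm1$ and the given signature, and let $J(x_1,\dots,x_d)=(x_2,\dots,x_d,0)$. Put
\[
Q_\xi[x]=D[(1-\xi J)^{-1}x]=\sum_{i=1}^dD_{ii}\,(x_i+\xi x_{i+1}+\dots+\xi^{d-i}x_d)^2 .
\]
Let $n=2d-2$, $\lambda=n(1+\kappa)$, $m_1=1$, $m_{k+1}=\lceil\lambda m_k\rceil$ and $q_k=3^{m_k}$. We take $Q=Q_\xi$ with $\xi=\sum_k1/q_k$.

\emph{The type.} The partial sums $p_k/q_k$ satisfy $|\xi-p_k/q_k|\asymp q_k^{-\lambda}$. For any other fraction $u/v$, take the least $k$ with $q_{k+1}\ge4vq_k$. Then $q_k\ll v^2$ and $|\xi-u/v|\ge1/(2vq_k)$. Hence $|\xi-u/v|\gg v^{-\lambda}$ for all fractions.

We now use a familiar argument on the Veronese curve; compare \cite{BB}. The $(i,j)$ entry of $Q_\xi$ is an integer polynomial in $\xi$ of degree $i+j-2$ with leading coefficient $\pm1$. So $1,\xi,\dots,\xi^n$ are integer combinations of the entries. Suppose that $\|B-tQ\|\le c\|B\|^{-\kappa}$ for an integral $B\neq0$ and a small $c$. Then $|t|\asymp\|B\|$, and there are integers $x_i=t\xi^i+O(c|t|^{-\kappa})$ for $0\le i\le n$. As $\kappa\ge1$, the integers $x_{i-1}x_{i+1}-x_i^2$ vanish. So the $x_i$ form a geometric progression, whose ratio $u/v$ in lowest terms satisfies $v^n\mid x_0$. Thus $|\xi-u/v|\ll c|t|^{-1-\kappa}\ll cv^{-\lambda}$, which is impossible for small $c$. Hence $Q$ has type $\kappa$.

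\emph{The remainder.} Let $p/q=p_k/q_k$, $U=q-pJ$ and $P[x]=D[U^{-1}x]=q^{-2}Q_{p/q}[x]$. Let $j\equiv1\pmod3$. Then $\Lambda_{jP}=P^{-1}\Z^d$ has index $q^{2d}$, and all its minima are $\asymp q^2$. To compute $\mathcal G(jP)$, replace $x$ by $x+Um$ and average over $m\in\Z^d$. Only those $x$ with $2jU^{-1}x\in\Z^d$ survive. This condition means $x\in U\Z^d$, so $\mathcal G(jP)=q^{-d}$.

Let $r=\lfloor q^{\lambda/2-\eps'}\rfloor$ with $\eps'>0$ small. Fix a non-zero smooth function $f\ge0$ supported in $[1,2]$, and put
\[
\Phi(s)=\sum_{j\equiv1\,(3)}f(j/q^2)\,e(js/q^2).
\]
For these $j$ we have $\|jq^{-2}Q-jP\|\ll q^{-\lambda}$. By Lemmas \ref{gauss} (2) and \ref{weyl}, the left side of \eqref{test} has modulus $\gg q^{2-d}r^d$. By Poisson summation, $|\Phi(s)|+|\Phi'(s)|\ll q^2(1+\operatorname{dist}(s,\frac13q^2\Z))^{-2}$. So for $L=1$ the integral on the right of \eqref{test} is $\ll r^2$. Hence $\cR_1(r)\gg r^{d-2}q^{2-d}$. Since $\nu=2(d-2)/\lambda$ and $\eps'$ is arbitrary, the assertion follows.
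\end{proof}

\section{Lemmas}

\begin{lemma}\label{volume}
Let $M\in C_r$. Every section of $\{x\in C_{2r}:a\le Q[x-M]\le b\}$ by a hyperplane $x_j=s$ has $(d-1)$-dimensional volume $\ll(b-a)r^{d-3}$.
\end{lemma}

\begin{proof}
On $x_j=0$ the form has rank at least $d-2\ge3$. Diagonalize it, fix all variables except three with non-zero coefficients, and complete the squares. It remains to note that a non-degenerate ternary form maps Lebesgue measure on a ball of radius $O(r)$ about the origin to a measure of density $O(r)$. This is clear in polar or cylindrical coordinates.
\end{proof}

\begin{lemma}\label{weyl}
Let $w$ be supported in $C_{2r}$ and be a tensor product of functions of total variation $O(1)$. Let $\theta(t)$ and $\theta_0(t)$ be the sum over $\Z^d$ and the integral of $w(x)e(\frac t2Q[x-M])$. For $r\ge2$ and $0<|t|\ll r$,
\[
|\theta(t)|^2\ll r^d(\log r)^d\,\alpha(t,r^{-2}),\qquad|\theta_0(t)|^2\ll|t|^{-d}(\log r)^d .
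\]
\end{lemma}

\begin{proof}
Weyl differencing gives $|\theta(t)|^2\ll\sum_{n\in\Z^d\cap C_{4r}}\prod_j\min\{r,|(m-tQn)_j|^{-1}\}$, where $m$ is an integer point nearest to $tQn$. A set of bounded diameter contains $\ll\alpha(t,r^{-2})$ points of $\Lambda(t,r^{-2})$. Now sum over the unit cubes in which $r(m-tQn)$ can lie. Similarly $|\theta_0(t)|^2\ll\int_{C_{4r}}\prod_j\min\{r,|(tQx)_j|^{-1}\}\,dx$.
\end{proof}

\begin{lemma}\label{recursion}
Let $T\ge1$ be an integer, and let $\Sigma(r)$ be the supremum of $r^{1/2}T^{-1}\sum_{t\in\cT}h(P_t)^{-1/2}$ over all $r$-admissible sets. For $\eta>0$ and $r\ge1$,
\[
G^*(r)\ll r^\eta\Bigl(1+\sup_{1\le r'\le r}\Sigma(r')\Bigr).
\]
\end{lemma}

\begin{proof}
Let $D$ be a large integer; constants are independent of $D$ unless indicated. Put $u_s(x_1,x_2)=(x_1,x_2-sQx_1)$ and $a(x_1,x_2)=(x_1/D,Dx_2)$. Then $au_s\Lambda(t,y)=\Lambda(t+sy,y/D^2)$. These maps belong to an action of $\mathrm{SL}_2(\R)$ isomorphic to $d$ copies of the standard one.

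Let $v\in\bigwedge^k\R^{2d}$ be a unit vector. It has size $\gg1$ in some irreducible component, of highest weight $j\le\min\{k,2d-k\}$. Hence $|au_sv|\gg\max\{D^j|p(s)|,D^{-j}\}$, where $p$ is a polynomial of degree at most $j$ and of norm $\gg1$. If $j\ge1$, the set where $|p|\le x$ has measure $\ll x^{1/j}$ in $[0,1]$. So $\int_0^1|au_sv|^{-1/2}ds$ is $\ll1$ for $j\le2$. For $j\ge3$ it is $\ll D^{-1}F^{1/j-1/2}$ whenever $|au_sv|\gg F$ on $[0,1)$. Taking $F=D^{-j}$, we get
\begin{equation}\label{contract}
\int_0^1|au_sv|^{-1/2}\,ds\ll D^{(d-5)/2}|v|^{-1/2}
\end{equation}
for $j\le d-1$. The same bound holds for $j=k=d$ if $|au_sv|\ge cD^{2-d}|v|$ on $[0,1)$, because $d/2-3+2/d\le(d-5)/2$. Here $c$ is a small constant.

Call $v\in\bigwedge^d\R^{2d}$ \emph{exceptional} if $|au_sv|<cD^{2-d}|v|$ for some $s\in[0,1)$. The map $a$ multiplies every coordinate other than that along $\bigwedge^d(\R^d\times0)$ by at least $D^{2-d}$. So all these other coordinates of $u_sv$ are at most $c|v|$. Suppose that an exceptional $v$ represents a primitive subgroup of $\Lambda(t,y)$ which is Lagrangian for the standard symplectic form $\omega$. Then this subgroup comes from the graph of a rational symmetric matrix $P$, and
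\begin{equation}\label{exc}
\|P-(t+sy)Q\|\le y,\qquad|v|\asymp h(P)\,y^{d/2}.
\end{equation}

Let $\Omega\ge2$ bound the norms of $(au_s)^{\pm1}$, $0\le s\le1$, on all exterior powers. Let $f(t,y)$ be the maximum of $\Omega^{-2k(2d-k)}|\Gamma|^{-1}$ over all $k$ and all primitive $\Gamma\subset\Lambda(t,y)$ of rank $k$. Then $f\asymp_D\alpha$. Suppose that $\Gamma$ attains the maximum for the lattice $au_s\Lambda(t,y)$. For any other primitive $\Gamma'$ of the same rank, the inequality $|\Gamma\cap\Gamma'|\,|\Gamma+\Gamma'|\le|\Gamma|\,|\Gamma'|$ gives $|\Gamma'|\ge\Omega^4|\Gamma|$. Hence $(au_s)^{-1}\Gamma$ is the unique subgroup of its rank with least covolume in $\Lambda(t,y)$. If the rank is $d$, it is Lagrangian, since a primitive subgroup of a symplectic lattice and its $\omega$-complement have equal covolumes.

Thus $f(t+sy,y/D^2)$ is controlled, for all $s$, by at most one vector $v$ in each exterior power. By \eqref{contract} and \eqref{exc},
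\[
\int_0^1f(t+sy,y/D^2)^{1/2}\,ds\le CD^{(d-5)/2}f(t,y)^{1/2}+C_D\,h(P)^{-1/2}y^{-d/4},
\]
where the last term occurs only in the exceptional case. Take $y=D^{-2i}$ and sum over $t\in y\Z\cap[T,2T)$. The points $t+sy$ in \eqref{exc} form $O(1)$ sets that are $D^i$-admissible. Also $f(t,y)$ changes by a bounded factor when $t$ moves by $y$. So the numbers $G_i=D^{i(5-d)/2}T^{-1}\int_T^{2T}f(t,D^{-2i})^{1/2}dt$ satisfy
\[
G_{i+1}\le CG_i+C_D\Sigma(D^i).
\]
Non-zero vectors of $\Lambda(t,1)$ have length at least $1$, so $G_0\ll1$. Choose $D$ with $C\le D^{\eta/2}$ and iterate.
\end{proof}

In the next four lemmas we work under the hypotheses of Theorem \ref{count}, with $r$ large.

\begin{lemma}\label{pencil}
Let $\cT'\subset\cT$. Suppose that $H\le r$, or that there is a rational hyperplane $F\subset\R^d$ such that the maps $P_t|_F:F\to\R^d$, $t\in\cT'$, are all proportional. Then $\#\cT'\lesssim TH^{1/2}\rho_T(r)$.
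\end{lemma}

\begin{proof}
Write $P=P_t$ as $uB/w$, with $B$ a primitive integral matrix and $u,w$ coprime positive integers. Put $w_0=\gcd(w,\det B)$, $v=w/w_0$ and $P^\circ=B/w_0$. Then $P=(u/v)P^\circ$, and the Smith normal form of $B$ shows that $\Lambda_P=v\Lambda_{P^\circ}$. All these integers are at most $X^{O(1)}$. We may therefore assume that $u$ and $v$ lie in fixed dyadic ranges, whose sizes we denote by the same letters. Then
\[
\|P^\circ\|\asymp Tv/u,\qquad h(P^\circ)\asymp Hv^{-d},\qquad\vartheta(P^\circ)\ll r^{-2}T^{-1}.
\]
By the divisor bound, a line through the origin contains $\lesssim1$ matrices $P^\circ$, hence $\lesssim uv$ matrices $P$. Since $v\gg\max\{1,\|P^\circ\|/T\}$, we have
\begin{equation}\label{oneline}
uv\asymp TH^{1/2}\,v^{2-d/2}\,W(P^\circ)^{-1}\ll TH^{1/2}\rho_T(r).
\end{equation}
It remains to count the lines.

Let $H\le r$. The integral matrices $h(P^\circ)P^\circ$ lie in a symmetric cylinder about $\R Q$, of length $\asymp TH/(uv)$ and radius $\asymp H/(uvr^2)\ll1$. If the integer points of this cylinder span a space of dimension $k\ge2$, their number is $\ll$ the volume of its section by that space, which is $\ll TH^2/(uvr)^2$. Therefore $\#\cT'\lesssim uv+TH^2/r^2\le uv+T(H/r)^{1/2}$, as required.

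In the second case write $|\Lambda_P\cap F|=q^{d-1}$ and $h(P)=q^{d-1}m$. Thus $q\ge1$, and $m$ is the least positive distance from a point of $\Lambda_P$ to $F$. We may assume that $q$ and $m$ also lie in fixed dyadic ranges. For two of our matrices, Minkowski's theorem gives a non-zero $n\in\Lambda_{P_t}\cap\Lambda_{P_{t'}}\cap F$ with $|n|\ll q^2$. Then $1\le|(P_t-P_{t'})n|\ll|t-t'|q^2$, so
\begin{equation}\label{q2}
\#\cT'\ll Tq^2 .
\end{equation}

Let $\xi$ be a unit normal to $F$, and let $B_*$ be one of the matrices $P_t$ scaled to norm $1$. By symmetry, each $P^\circ$ has the form $x(B_*+\zeta\xi\xi^{T})$. Here $x\asymp Tv/u$ and $\zeta\ll r^{-2}T^{-1}$. Take two such matrices $P_1^\circ,P_2^\circ$ with $\zeta_1\ne\zeta_2$. As above, some non-zero $n\in F$ with $|n|\ll(q/v)^2$ is mapped by both to integer vectors. Let $k_1,k_2$ be corresponding non-zero coordinates of these parallel vectors. Then $k_2\ll(Tv/u)(q/v)^2$ and
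\[
k_2P_1^\circ-k_1P_2^\circ=k_2x_1(\zeta_1-\zeta_2)\,\xi\xi^T .
\]
As a bilinear form, the left side is integral on $\Lambda_{P_1^\circ}\times\Lambda_{P_2^\circ}$. Evaluate it on vectors at distance $\asymp m/v$ from $F$. This gives $|\zeta_1-\zeta_2|\gg(uv)^2/(Tqm)^2$. So there are $\ll1+T(qm)^2/(uvr)^2$ lines. Together with \eqref{q2} we obtain
\[
\#\cT'\lesssim uv+Tq^2\min\{1,(m/r)^2\}\le uv+T(q^4m/r)^{1/2}.
\]
Since $d\ge5$, we have $q^4m\ll H$. Now use \eqref{oneline}.
\end{proof}

We now fix a critical interval $I=[t_0,t_0+\ell)$ and use the notation of \eqref{RK} and \eqref{critical}. Recall that $K\gg1$, so that $R\gg X^{C_2\eta}$. In the next three lemmas the exponents hidden in $\lesssim$ do not depend on $C_1$ or $C_2$.

Let $L_t=\{(n,P_tn):n\in\R^d\}$. These are pairwise transversal rational Lagrangian subspaces of $\R^{2d}$. We measure lengths in $\R^{2d}$ in the \emph{local coordinates}
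\[
(n,m)\mapsto\bigl(\ell^{1/2}n,\ \ell^{-1/2}(Q^{-1}m-t_0n)\bigr).
\]
In these coordinates $\omega$ and its inverse are bounded, and every subgroup of $\Z^{2d}$ has covolume $\gg1/A$. For $t\in\cT\cap I$, the space $L_t$ is the graph of a matrix $s_t+O(R^{-2})$, where $s_t=(t-t_0)/\ell$ is a scalar, and $|L_t\cap\Z^{2d}|\asymp K$.

Take four points of $\cT\cap I$ at mutual distances at least $\ell/Y$, with data $L_i$ and $s_i$. Let $z_1,\dots,z_4\in\Z^2$ be primitive and pairwise independent. Write $[ij]=\det(z_i,z_j)$ and
\[
\Pi=\prod_{i<j}[ij],\qquad c_i=(-1)^i\prod_{\substack{j<l\\ j,l\ne i}}[jl],\qquad
\gamma=\gcd(c_1,\dots,c_4),\qquad\chi=\bigl|[12][34]\bigr| .
\]
Choose a real matrix $g$ with $|\det g|=1$ such that $gz_i$ is parallel to $(1,s_i)$ for $i\le3$. Define
\[
E=\{\phi\in\Hom(\R^2,\R^{2d}):\phi(z_i)\in L_i\text{ for }i=1,\dots,4\},\qquad k=\dim E.
\]
Let $\|\phi\|$ be the Euclidean norm of the matrix $\phi g^{-1}$ in local coordinates. Let $E_\Z=E\cap\Hom(\Z^2,\Z^{2d})$. Let $\cD$ be the index of the group generated by all $\phi(\Z^2)$, $\phi\in E_\Z$, in the primitive subgroup of $\Z^{2d}$ with the same span. Note that $\cD$ depends only on $E$.

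\begin{lemma}\label{four}
\begin{enumerate}
\item For $\phi\in E$ let $u(\phi)\in\R^d$ be the first local component of $\phi g^{-1}(1,0)$. Then $\phi g^{-1}$ differs from the map $(p,p')\mapsto(pu(\phi),p'u(\phi))$ by $\lesssim R^{-2}|u(\phi)|$. Moreover $k\le d$ and $\cD\ll A|E_\Z|^2$. If $k\ge1$, then $gz_4$ is parallel to a vector $(1,s_4')$ with $|s_4'-s_4|\lesssim R^{-2}$.
\item If $gz_4$ is parallel to $(1,s_4')$ with $|s_4'-s_4|\lesssim\tau$, where $R^{-2}\le\tau\le R^{-1}$, then
\begin{equation}\label{foureq}
|E_\Z|^2\lesssim\gamma^d\gcd(\cD,\Pi^{2d})\,K^4\tau^{d-k}\chi^{d-2k}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $\phi g^{-1}(1,s)=(u+su_1,v+sv_1)$. The quadratic polynomial $v+s(v_1-u)-s^2u_1$ is $\ll R^{-2}(|u|+|u_1|)$ at $s_1,s_2,s_3$. By interpolation, $v$, $v_1-u$ and $u_1$ are $\lesssim R^{-2}|u|$. This uses only the first three conditions on $\phi$, and it gives $k\le d$. The evaluation map $\R^2\otimes E\to\R^{2d}$ distorts lengths by a bounded factor, so $|E_\Z|^2/\cD\gg1/A$. The last claim follows from $\phi(z_4)\in L_4$ for a non-zero $\phi$.

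(2) Put $s_i'=s_i$ for $i\le3$, and write $gz_i=\lambda_i(1,s_i')$. Then $|[ij]|\approx|\lambda_i\lambda_j|$. Hence $|\lambda_1\lambda_2\lambda_3\lambda_4|\approx\chi$ and $|\lambda_i^2c_i|\approx\chi^2$. Consider
\[
\Psi:L_1\oplus\dots\oplus L_4\to\R^2\otimes\R^{2d},\qquad(w_i)\mapsto\sum_igz_i\otimes w_i,
\]
with the norm $(\sum|\lambda_iw_i|^2)^{1/2}$ on the source. The integral points of the source form a lattice $\Gamma$ with $|\Gamma|\approx\chi^dK^4$. Parametrize $\lambda_iw_i$ by its first component $x_i$. Then $\Psi$ differs by $\lesssim\tau$ from the map $(x_i)\mapsto\sum(1,s_i)\otimes(1,s_i)\otimes x_i$, which has rank $3d$. So all singular values of $\Psi$ are $\ll1$, and the last $d$ of them are $\lesssim\tau$.

We have $\sum c_iz_i\otimes z_i=0$. Comparing dimensions, the solutions of $\sum z_i\otimes w_i=0$ with $w_i\in\R^{2d}$ are exactly the tuples $w_i=c_i\phi(z_i)$ with $\phi\in\Hom(\R^2,\R^{2d})$. This identifies $\ker\Psi$ with $E$ and multiplies lengths by $\approx\chi^2$. Let $E'=\{\phi\in E:c_i\phi(z_i)\in\Z^{2d}\text{ for all }i\}$ and $\iota=[E':E_\Z]$. Then
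\[
|\Gamma\cap\ker\Psi|\approx\chi^{2k}|E_\Z|/\iota .
\]
The lattice $g\Z^2\otimes\Z^{2d}$ is unimodular for the form $\det\otimes\,\omega$. Identify it with $\Hom(\Z^2,\Z^{2d})$ by means of $\det$. As the $L_i$ are Lagrangian, the orthogonal complement of the image of $\Psi$ is $E$. A primitive subgroup and its complement have comparable covolumes, so $|\Psi\Gamma|\gg|E_\Z|$. Now $|\Psi\Gamma|\,|\Gamma\cap\ker\Psi|$ equals $|\Gamma|$ times the product of the $4d-k$ non-zero singular values. This gives
\[
|E_\Z|^2\lesssim\iota\,K^4\tau^{d-k}\chi^{d-2k}.
\]

It remains to bound $\iota$. The vectors $c_iz_i$ generate a lattice $\gamma(\Z\zeta+\Z N\zeta')$, where $\zeta,\zeta'$ is a basis of $\Z^2$. Here $N$ divides $c_1c_2[12]=\pm\Pi\,[34]$, and hence it divides $\Pi^2$. The lattice $E''=\gamma E'$ satisfies $NE''\subset E_\Z\subset E''$, so $[E'':E_\Z]$ divides $\Pi^{2d}$. This index also divides $\cD$, because evaluation embeds $\zeta\otimes E''+\zeta'\otimes E_\Z$ in $\Z^{2d}$. Finally $\iota=\gamma^k[E'':E_\Z]$.
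\end{proof}

\begin{lemma}\label{structure}
There is a point $t_I\in\cT\cap I$ such that the last two successive minima of $\Lambda_{P_{t_I}}\subset\R^d$ have product $\ll(KR)^{1/2}/\ell$. Furthermore there are a rational subspace $E_I\subset\Hom(\R^2,\R^{2d})$ of dimension $d-1$ with a Euclidean norm, and an affine map $z:\R\to\R^2$ with derivative $z'$ and $|\det(z(t),z')|\asymp1$, which have the following properties.
\begin{enumerate}
\item Non-zero elements of $E_I$ are injective. The space $E_I$ has a basis of integral maps with $\|\phi_1\|\le\dots\le\|\phi_{d-1}\|$ and $\|\phi_2\|\,\|\phi_{d-1}\|\lesssim(KR)^{1/2}$.
\item Define $N(t),\psi_I(t)\in\Hom(E_I,\R^d)$ by writing, in the original coordinates,
\[
\phi(z(t))=\bigl(N(t)\phi,\ Q(tN(t)+\psi_I(t))\phi\bigr).
\]
Then $|N(t_0)\phi|\asymp\|\phi\|$, and $\|\psi_I\|\lesssim r^{-2}$ on $I$.
\item There is a linear functional $\Theta$ of norm $\ll1$ with $\Theta(N(t))=1$ and $\Theta(\psi_I(t))=0$ for all $t$.
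\end{enumerate}
\end{lemma}

\begin{proof}
Since $I$ is rich, it contains a set $\mathcal C$ of at least $X^{\eta^2}/2$ points of $\cT$ at mutual distances at least $\ell/Y$. Take two of them, and in each lattice $L_t\cap\Z^{2d}$ take vectors realizing the first $d-2$ minima. These $2d-4$ vectors are independent, so the product of their lengths is $\gg1/A$. For one of the two lattices, therefore, the last two minima have product $\ll KA^{1/2}\le(KR)^{1/2}$. Rescaling gives $t_I$.

\emph{Step 1: any four points of $\mathcal C$ give $k\ge d-1$ for a suitable $z_4$.} Take $z_1,z_2,z_3$ to be $(1,0),(0,1),(1,1)$. Then $\|g^{\pm1}\|\lesssim1$, and $g^{-1}(1,s_4)$ is parallel to a vector $(1,x)$ with $|x|\approx|x-1|\approx1$. By Dirichlet's theorem there is a primitive $z_4=(q,p)$ with $1\le q\le R$ and $|x-p/q|\le1/(qR)$. Here $\gamma=1$ and $\chi\approx q$. Since $\cD\ll A|E_\Z|^2$, inequality \eqref{foureq} gives
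\[
1\lesssim AK^4\tau^{d-k}q^{d-2k}.
\]
If $k=0$, take $\tau=1/(qR)$; the right side is then $AK^4R^{-d}$. If $1\le k\le d-2$, take $\tau=R^{-2}$; the right side is then at most $AK^4R^{-4}$. But $AK^4R^{-4}\le(K/R)^3\le X^{-3C_2\eta}$ by \eqref{critical}. Both cases are thus impossible.

\emph{Step 2: one space for the whole cluster.} Call a subset of $\mathcal C$ \emph{aligned of rank $k$} if there are a rational $k$-dimensional space $E\subset\Hom(\R^2,\R^{2d})$ and primitive, pairwise independent vectors $z_t\in\Z^2$ such that $\phi(z_t)\in L_t$ for all $\phi\in E$ and all $t$ in the subset. We claim that $\mathcal C$ is aligned of rank $d-1$.

Number the points of $\mathcal C$, and choose rational symplectic coordinates with $L_1=\R^d\times0$ and $L_2=0\times\R^d$. For $j\ge3$ the space $L_j$ is the graph of an invertible symmetric matrix $B_j$. Step 1, applied to the points $1,2,i,j$, says that $B_j-x_{ij}B_i$ has rank at most one for some rational $x_{ij}\ne0$. In particular $B_j=x_jB_3+V_j$ with $V_j$ symmetric of rank at most one, where $x_3=1$ and $V_3=0$. Then
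\[
B_j-x_{ij}B_i=(x_j-x_{ij}x_i)B_3+V_j-x_{ij}V_i .
\]
As $d>3$, the coefficient of $B_3$ must vanish. So $V_j-x_{ij}V_i$ has rank at most one, and all non-zero $V_j$ have the same kernel. Let $F$ be a rational hyperplane on which every $V_j$ vanishes. The maps $(p,p')\mapsto(pv,p'B_3v)$ with $v\in F$ form the required space, with $z_j$ parallel to $(1,x_j)$ for $j\ge3$. The $z_j$ are pairwise independent because the $L_j$ are transversal.

If $\mathcal C$ has a subset that is aligned of rank $d$ and has at least $(\#\mathcal C)^{1/2}$ points, replace $\mathcal C$ by this subset and put $k=d$. Otherwise put $k=d-1$. Let $E$ and $z_t$ be the corresponding data, and let $n=\#\mathcal C\gg X^{\eta^2/2}$. Each of these data is obtained by linear algebra from a bounded number of the $P_t$. They may therefore be described by integers of size $X^{O(1)}$.

\emph{Step 3: four points with small common divisors.} Fix $\theta>0$, small in terms of $\eta$ and $d$. For a lattice $Z\subset\Z^2$ let $n(Z)$ be the number of $z_t$ in $Z$. Among the lattices with $n(Z)\ge2$, choose one that maximizes $n(Z)[\Z^2:Z]^\theta$. Its index is at most $X^{O(1)}$, so $n':=n(Z)\ge n^{2/3}$. Keep only the points with $z_t\in Z$, and identify $Z$ with $\Z^2$ by a reduced basis. The $z_t$ remain primitive, and a sublattice of index $m$ now contains at most $\max\{1,n'm^{-\theta}\}$ of them. Let $\cD\le X^{O(1)}$ be the index attached to $E$ after this identification.

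For fixed $t$, the condition $m\mid\det(z_t,z)$ defines a sublattice of index $m$. By the divisor bound, for any given non-zero integer $m_0$ of size $X^{O(1)}$, only $o(n')$ points $t'$ have $\gcd(\det(z_t,z_{t'}),m_0)>X^\eta$. We can therefore choose four points in succession so that, for $i<j$,
\[
\gcd\Bigl([ij],\ \cD\prod_{l<l'<j}[ll']\Bigr)\le X^\eta .
\]
If $k=d-1$, we also avoid those fourth points for which the space in Lemma \ref{four} has dimension $d$. That space would be determined by the first three points, so these fourth points are aligned of rank $d$, and there are fewer than $n^{1/2}$ of them. In both cases the space in Lemma \ref{four} is now exactly $E$.

By construction $\gcd(\cD,\Pi^{2d})\lesssim1$. The number $\gamma$ divides $[12][13][23]$, $[23][24][34]$ and $[12][14][24]$. Hence
\[
\gamma\le\gcd([12],[23])\prod_{i\le3}\gcd([i4],c_4)\lesssim1.
\]
Now \eqref{foureq} with $\tau=R^{-2}$ gives $|E_\Z|\lesssim K^2R^{k-d}$.

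\emph{Step 4: conclusion.} Let $\phi_1,\dots,\phi_k$ realize the successive minima $\mu_1\le\dots\le\mu_k$ of $E_\Z$. Let $E_I$ be spanned by the first $d-1$ of them. For any set of indices, the groups $\phi_i(\Z^2)$ generate a subgroup of $\Z^{2d}$ of covolume $\ll\prod\mu_i^2$. So every partial product of the $\mu_i$ is $\gg A^{-1/2}$. If $k=d-1$, then $\mu_2\mu_{d-1}\lesssim A^{1/2}K^2/R\le A^{1/2}K$. If $k=d$, the indices $2,3,d-1,d$ are distinct, and $(\mu_2\mu_{d-1})^2\le\mu_2\mu_3\mu_{d-1}\mu_d\lesssim A^{1/2}K^2$. As $1\le A\le R/K$, this proves (1).

Choose $\phi_*\in E_I$ such that $u_*=u(\phi_*)$ is a unit vector. For $\zeta\in\R^2$, let $\tilde g\zeta$ be the pair of scalar products of $u_*$ with the two local components of $\phi_*(\zeta)$. By Lemma \ref{four} (1), $\|\tilde gg^{-1}-1\|\lesssim R^{-2}$. Put
\[
z(t)=\ell^{1/2}\tilde g^{-1}(1,s),\qquad s=(t-t_0)/\ell .
\]
If $\phi\tilde g^{-1}(1,s)=(u+su_1,v+sv_1)$ in local coordinates, then
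\[
N(t)\phi=u+su_1,\qquad\psi_I(t)\phi=\ell\bigl(v+s(v_1-u)-s^2u_1\bigr).
\]
Since $\ell R^{-2}=r^{-2}$, Lemma \ref{four} (1) gives (2). By the definition of $\tilde g$, the functional $\Theta(V)=\langle u_*,V\phi_*\rangle$ satisfies (3).
\end{proof}

\begin{lemma}\label{rigid}
Let $S$, $\cT'$ and $J_I$ be as in the proof of Theorem \ref{count}.
\begin{enumerate}
\item For $t\in\cT'\cap J_I$ we have $\|\psi_I(t)\|\ll r^{-2}$.
\item If $J_I$ has radius $2T$, there is a rational hyperplane $F\subset\R^d$ such that the maps $P_t|_F$, $t\in\cT'$, are all proportional.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\psi=\psi_I$. Both $N$ and $tN+\psi$ are affine in $t$, so $N'=-\psi''/2$. On $J_I$ the quadratic polynomial $\psi$ is bounded by $Sr^{-2}$, and $|J_I|\ge\ell$. Hence on $J_I$ we have
\begin{equation}\label{markov}
\|N'\|\ll Sr^{-2}|J_I|^{-2},\qquad
\|\psi'(t)\|+\|N(t)-N(t_0)\|+r^{-2}\|N'\|\ll S/R^2=o(1)
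\end{equation}
as $X\to\infty$. We first prove the following claim.

\emph{Let $\Gamma\subset\R^d$ be a lattice whose last two minima have product $\ll(KR)^{1/2}/\ell$. Let $\pi:\R^{2d}\to\R^d$ be linear with $\langle\Gamma,\pi\Z^{2d}\rangle\subset\Z$. Suppose that, for some basis $\zeta_1,\zeta_2$ of $\R^2$ with $|\det(\zeta_1,\zeta_2)|\asymp1$, the map $\phi\mapsto\pi\phi(\zeta_1)$ on $E_I$ has norm $\ll Sr^{-2}$, while $\phi\mapsto\pi\phi(\zeta_2)$ is injective and has norm $\ll1$. Then there is a rational $\zeta\ne0$ with $\pi\phi(\zeta)=0$ for all $\phi\in E_I$.}

Let $n_1,\dots,n_d$ realize the minima of $\Gamma$, and consider the integral linear forms $f_{ij}(\zeta)=\langle n_i,\pi\phi_j(\zeta)\rangle$. A plane cannot be orthogonal to a hyperplane. So $f_{ij}\ne0$ for some $i\le d-1$ and $j\le2$. The determinant of this form with any $f_{i'j'}$ is an integer of size
\[
\ll|n_{d-1}|\,|n_d|\,\|\phi_2\|\,\|\phi_{d-1}\|\,Sr^{-2}\lesssim KS/R=X^{-C_1\eta}.
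\]
It vanishes if $C_1$ is large. So all the forms have a common rational zero, and the claim follows.

(1) Take $\Gamma=\Lambda_{P_t}$ and $\pi(n,m)=m-P_tn$. Put $V=Q^{-1}P_t-t$, so that $\|V\|\ll r^{-2}$. Then $\pi\phi(z(t))=QD_1\phi$ and $\pi\phi(z')=QD_2\phi$, where
\[
D_1=\psi(t)-VN(t),\qquad D_2=N(t)+\psi'(t)-VN'.
\]
By \eqref{markov}, $D_1=\psi(t)+O(r^{-2})$ and $D_2=N(t_0)+o(1)$. So the claim applies. It gives $\zeta_t\ne0$ with $\phi(\zeta_t)\in L_t$ for all $\phi\in E_I$. Equivalently, $D_1=xD_2$ for a real number $x$. Applying $\Theta$ gives $x\ll r^{-2}$, and hence $\|\psi(t)\|\ll r^{-2}$.

(2) Now $J_I$ contains $0$ and all of $\cT'$. Since $(KR)^{1/2}/\ell\gg1$, we may take $\Gamma=\Z^d$ in the claim. The argument of (1), with $t=0$ and the zero matrix in place of $P_t$, gives a rational $\zeta_0$ with $\phi(\zeta_0)=(n_\phi,0)$ for all $\phi\in E_I$. By \eqref{markov}, $\|N'\|\ll Sr^{-2}$. So the claim also applies to $\pi(n,m)=n$, with the basis $z',z(t_0)$. It gives $\zeta_\infty$ with $\phi(\zeta_\infty)=(0,m_\phi)$ for all $\phi\in E_I$.

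Non-zero elements of $E_I$ are injective. Hence $\zeta_0,\zeta_\infty$ are independent, and $F=\{n_\phi:\phi\in E_I\}$ is a rational hyperplane. For $t\in\cT'$ write $\zeta_t=x\zeta_0+x'\zeta_\infty$. Then $(xn_\phi,x'm_\phi)\in L_t$. As $L_t$ is a graph, $x\ne0$, and $P_tn_\phi=(x'/x)m_\phi$ for all $\phi\in E_I$.
\end{proof}

The last lemma is needed only for the lower bounds.

\begin{lemma}\label{gauss}
Let $P$ be invertible.
\begin{enumerate}
\item For some $0\le k\le d$ we have $|\mathcal G(2^kP)|\ge h(2^kP)^{-1/2}$.
\item Fix $\eps>0$ and let $r\to\infty$ through integers. If the minima of $\Lambda_P$ are $\ll r^{1-\eps}$ and $\|P-tQ\|\ll r^{-2-\eps}$, then, uniformly in $P$ and $t$,
\[
\sum_{x\in\Z^d\cap C_r}e(tQ[x])=(2r+1)^d\,\mathcal G(P)+o\bigl(r^dh(P)^{-1/2}\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Expand $e(P[x])$ in the characters $\xi\in\Lambda_P^*/\Z^d$ of $\Z^d/\Lambda_P$. By differencing, the squared modulus of the coefficient at $\xi$ is
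\[
h(P)^{-1}\sum_{n\in\Lambda_{2P}/\Lambda_P}e(P[n]-\langle\xi,n\rangle).
\]
The summand is a character of a group of order at most $2^d$. So all coefficients are $\ll h(P)^{-1/2}$. Moreover $|\mathcal G(P)|\ge h(P)^{-1/2}$ if the form $P[n]$, which takes values in $\frac12\Z$ on $\Lambda_{2P}$, is integral there.

(1) Over the $2$-adic integers, $P$ is an orthogonal sum of at most $d$ blocks $2^{-j}U_j$ with $U_j$ unimodular. A block can violate the integrality condition for $2^kP$ only if $j=k+1$. So one of $k=0,\dots,d$ will do.

(2) The frequencies $\xi$ are $\gg r^{\eps-1}$ apart on the torus. Summing geometric series, we find that the non-zero frequencies contribute $\ll h(P)^{-1/2}r^{d-\eps}\log r$ to the sum of $e(P[x])$ over any box in $C_r$. In particular every such sum is $\ll r^dh(P)^{-1/2}$. Partial summation now removes the factor $e(tQ[x]-P[x])$, with an error $\ll r^{d-\eps}h(P)^{-1/2}$.
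\end{proof}

\begin{thebibliography}{BGHM22}

\bibitem[BB19]{BB} D.~Badziahin and Y.~Bugeaud. On simultaneous rational approximation to a real number and its integral powers, II. arXiv:1906.05508, 2019.

\bibitem[BG99]{BG} V.~Bentkus and F.~G\"otze. Lattice point problems and distribution of values of quadratic forms. \emph{Ann. of Math. (2)}, 150:977--1027, 1999.

\bibitem[BGHM22]{BGHM} P.~Buterus, F.~G\"otze, T.~Hille and G.~Margulis. Distribution of values of quadratic forms at integral points. \emph{Invent. Math.}, 227:857--961, 2022. arXiv:1004.5123.

\bibitem[Dav58]{Da} H.~Davenport. Indefinite quadratic forms in many variables. II. \emph{Proc. London Math. Soc. (3)}, 8:109--126, 1958.

\bibitem[Div70]{Di} B.~Divi\v s. \"Uber Gitterpunkte in mehrdimensionalen Ellipsoiden. \emph{Czechoslovak Math. J.}, 20:130--139, 1970.

\bibitem[DM93]{DM} S.~G. Dani and G.~A. Margulis. Limit distributions of orbits of unipotent flows and values of quadratic forms. \emph{Adv. Soviet Math.}, 16:91--137, 1993.

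\bibitem[Els07]{E} G.~Elsner. Values of special indefinite quadratic forms. arXiv:math/0703029, 2007.

\bibitem[EMM98]{EMM} A.~Eskin, G.~Margulis and S.~Mozes. Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture. \emph{Ann. of Math. (2)}, 147:93--141, 1998.

\bibitem[G\"ot04]{G} F.~G\"otze. Lattice point problems and values of quadratic forms. \emph{Invent. Math.}, 157:195--226, 2004.

\bibitem[Jar29]{J} V.~Jarn\'{\i}k. \"Uber Gitterpunkte in mehrdimensionalen Ellipsoiden. \emph{T\^ohoku Math. J.}, 30:354--371, 1929.

\bibitem[MM11]{MM} G.~Margulis and A.~Mohammadi. Quantitative version of the Oppenheim conjecture for inhomogeneous quadratic forms. \emph{Duke Math. J.}, 158:121--160, 2011.

\bibitem[Vaa85]{V} J.~D. Vaaler. Some extremal functions in Fourier analysis. \emph{Bull. Amer. Math. Soc. (N.S.)}, 12:183--216, 1985.

\end{thebibliography}
\end{document}
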